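# Principal components under general space–time dependence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limiting joint law of the leading eigenvalues and eigenvectors of a high dimensional sample covariance matrix when the data are dependent both across coordinates and across time. For Gaussian data, the covariance matrix of all the entries is arbitrary, subject to a bounded condition number and regularity of the spectral edge. No independence, separability, stationarity or decay of correlations is assumed. The result extends to non-Gaussian linear models, including vector ARMA processes with non-commuting coefficients. The leading eigenvalues converge to the Airy$_1$ process, and the projections of the eigenvectors are asymptotically Gaussian with an explicit covariance. In the presence of spikes we obtain the BBP transition, including its critical window. As an application, the eigenvalue-gap test for the number of factors has asymptotically exact level without any model for the noise correlations.

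## 1. Introduction

Principal component analysis is routinely applied to panels in which $p$ variables are recorded at $n$ times, with $p$ comparable to $n$. The noise in such a panel is usually correlated across variables and across time, and the approximate factor model [3] allows for both. The distribution theory needed for inference on principal components has been much more restrictive. It assumes independent observations, or a product structure for the two kinds of correlation. This paper removes that restriction.

We consider $Q=n^{-1}XX^\top$, where the $p\times n$ data matrix is
$$X=X^{g}+\sum_{a\in\mathcal A}\varepsilon_a\Phi_a .\tag{1.1}$$
Here $X^g$ is a centered Gaussian matrix with arbitrary correlations, the $\varepsilon_a$ are scalar innovations, and the $\Phi_a$ are deterministic matrices. Either part may be absent. We write $\|\cdot\|_F$ and $\|\cdot\|_*$ for the Frobenius and nuclear norms.

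**Assumption 1.1.** The following hold for a small constant $\tau>0$.

(i) *(On dimensionality)* $\tau\le p/n\le\tau^{-1}$.

(ii) *(On the covariance)* For every $p\times n$ matrix $B$,
$$\tau\|B\|_F^2\le \operatorname{Var}\operatorname{tr}(B^\top X)\le\tau^{-1}\|B\|_F^2 .$$

(iii) *(On the non-Gaussian part)* The $\varepsilon_a$ are independent of each other and of $X^g$. They have mean $0$, variance $1$, and $\mathbb E|\varepsilon_a|^k\le C_k$ for all $k$. Moreover,
$$|\mathcal A|\le n^{1/\tau},\qquad \max_a\|\Phi_a\|_*\le n^{1/6-\tau},\qquad \sum_a\|\Phi_a\|_*^2\le n^{7/3}.$$

For Gaussian data, (iii) is void.

**Example 1.2.** Let the columns of $X$ be $x_t=\sum_{k\ge0}\Psi_k\varepsilon_{t-k}$, where the coordinates of the innovations are as in (iii). Suppose that $\sum_k(1+k)\|\Psi_k\|\le C$ and that the spectral density matrix is bounded below. No relation among the $\Psi_k$ is required.

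Then (ii) holds. The innovation $\varepsilon_{it}$ has coefficient matrix $\sum_k\Psi_ke_ie_{t+k}^\top$, restricted to the observed times. These matrices have nuclear norms $O(1)$, with sum $O(n^2)$. Replacing the innovations older than $n^{10}$ by Gaussian ones changes $X$ by $O_{\mathbb P}(n^{-9})$ in norm, which affects none of our conclusions. So this process is covered.

### 1.1. Summary of previous related results

For independent observations, the Tracy–Widom law is due to Johnstone [20] and Soshnikov [29] in the white case. General population covariances were treated in [16, 21, 22]. The phase transition caused by spikes was found by Baik, Ben Arous and Péché [4]. The laws of the eigenvectors below and above the transition were obtained by Bloemendal, Knowles, Yau and Yin [8] and by Bao, Ding, Wang and Wang [6]. For real Gaussian models, the critical window was described by Bloemendal and Virág [9], by Bykhovskaya, Gorin and Sodin [11], and, for eigenvectors, by Bao, Wang and Zhu [7]. Recent work allows nonlinear dependence within an observation [13, 17, 26], but keeps different observations independent.

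With dependence across time, edge statistics are known for the separable model $X=AZB$ [14, 31]. They are also known for independent entries with a variance profile [15]. For linear processes, the limiting spectral distribution was found in [25] when the coefficients are simultaneously diagonalizable.

The edge universality theorems for correlated Hermitian matrices [1, 2] require decay of correlations and a nondegeneracy condition that the linearization of $Q$ does not satisfy. The inequalities of [5, 10] apply to general models such as (1.1), but with errors much larger than the fluctuation scale $n^{-2/3}$. To our knowledge, the limit law of the largest eigenvalue was not known even for a Gaussian vector moving average of order one with general coefficients.

### 1.2. An overview of our results

Theorem 2.3 gives the joint law of the leading eigenvalues and eigenvectors of $Q$. The dependence structure enters through a centering constant, a scale, and one covariance matrix. Theorem 2.4 adds finitely many spikes, either as factors or in the multiplicative form used in [6]. Section 3 derives a pivotal test for the number of factors.

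**Notation.** Constants $c,C$ depend only on the constants in the assumptions and on parameters declared fixed. We use $\lesssim$ and $\asymp$ accordingly; for symmetric matrices they refer to the positive semidefinite order. The number of negative eigenvalues of $A$ is $\operatorname{ind}A$. We set $N=p+n$ and let $P_1,P_2$ be the projections onto the two summands of $\mathbb R^p\oplus\mathbb R^n$. A symmetric matrix is *off-diagonal* if both of its diagonal blocks vanish.

**Organization.** Section 2 states the results and Section 3 gives the application. Section 4 analyzes the deterministic edge, Section 5 treats Gaussian data, and Section 6 proves the theorems. The two main technical propositions are proved in Appendices A and B.

## 2. Main results, proof strategy and novelties

### 2.1. Main results

Set
$$H=\frac1{\sqrt n}\begin{pmatrix}0&X\\X^\top&0\end{pmatrix},\qquad G(z)=(z-H)^{-1},\qquad \mathcal S(R)=\mathbb E[HRH].$$
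The deterministic edge is
$$E=\inf_{Z\succ0}\lambda_{\max}\big(Z^{-1}+\mathcal S(Z)\big).\tag{2.1}$$
For $z>E$, let $M(z)$ be the solution of
$$M(z)^{-1}=z-\mathcal S(M(z))\tag{2.2}$$
that is real analytic on $(E,\infty)$ and vanishes at infinity. It is block diagonal and positive definite.

**Assumption 2.1** *(Regular edge).* $\sup_{z>E}\|M(z)\|\le C$.

For $X=\Sigma^{1/2}Z$ this is the usual regularity condition [16, 21]. It excludes spikes hidden in the noise; spikes are added separately below.

**Proposition 2.2.** *Under Assumption 1.1, Assumption 2.1 holds in each of the following cases.*

*(a) The columns of $X$ form a stationary sequence whose autocovariance matrices satisfy $\sum_k(1+|k|)\|\Gamma_k\|\le C$. The rows either have the same property or split into at least $cp$ i.i.d. groups.*

*(b) The covariance matrix of the $pn$ entries has its spectrum in $[1-c_0,1+c_0]$, where $c_0>0$ depends only on the bounds for $p/n$.*

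Write $M=M(E)$, defined by continuity. Lemma 4.2 shows that there is a unique block diagonal $K\succ0$ as below, and we define $\gamma$ from it:
$$K=M\mathcal S(K)M,\qquad \operatorname{tr}K=1,\qquad \gamma=\big(\operatorname{tr}(M^{-1}K)^3\big)^{1/3}.\tag{2.3}$$
One has $K\asymp I/n$ and $\gamma\asymp n^{-2/3}$.

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process, so that $\mathfrak a_1$ has the law $\mathrm{TW}_1$. Let $g_1,g_2,\dots$ be independent $\mathcal N(0,I_q)$ vectors, independent of this process. The matrix Airy–Green function is the limit in probability
$$\mathcal G(\zeta)=\lim_{s\to+\infty}\Big[\sum_j g_jg_j^\top\Big(\frac1{\zeta-\mathfrak a_j}-\frac1{s-\mathfrak a_j}\Big)-\sqrt s\,I_q\Big].\tag{2.4}$$
For $q=1$ this is the function introduced in [11]. The existence of the limit is also shown in Section 6.

Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of $Q$. Let $\xi_j=2^{-1/2}(u_j,v_j)$ be formed from the $j$th left and right singular vectors of $X$, and multiplied by an independent random sign.

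**Theorem 2.3.** *Suppose that Assumptions 1.1 and 2.1 hold. Fix $q$ and let $U$ be a deterministic $N\times q$ matrix with $U^\top KU=I_q$. For every fixed $k$,*
$$\Big(\frac{\mu_j-E^2}{2E\gamma},\;U^\top\xi_j\Big)_{j\le k}\Longrightarrow(\mathfrak a_j,g_j)_{j\le k}.\tag{2.5}$$
*Moreover, there is a coupling in which, almost surely, (2.5) holds for all $k$ and*
$$\mathcal G_n(\zeta):=\gamma\,U^\top\big(G(E+\gamma\zeta)-M\big)U\longrightarrow\mathcal G(\zeta)\tag{2.6}$$
*locally uniformly on $\mathbb C\setminus\{\mathfrak a_j\}$.*

Thus a projection $\langle w,u_j\rangle$ of a leading eigenvector of $Q$ is asymptotically Gaussian with variance $2\langle w,P_1KP_1w\rangle$. For white noise, $E=1+\sqrt{p/n}$ and $2E\gamma$ is Johnstone's scale.

We now add spikes. Fix $r$, and consider one of two models.

**(F)** $Y=X+\sqrt n\,S$, where $S$ is deterministic of rank $r$, with arbitrary singular values $d_1\ge\dots\ge d_r>0$. Write
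$$\begin{pmatrix}0&S\\S^\top&0\end{pmatrix}=LDL^\top,$$
where $L$ has $2r$ orthonormal columns and $D=\operatorname{diag}(\pm d_i)$.

**(C)** $Y=\Sigma^{1/2}X$, where $\Sigma=I+\sum_{i\le r}d_iw_iw_i^\top$, the $w_i$ are orthonormal, and $d_i\ge\tau$. Let $L$ have columns $(w_i,0)$, and let $D=E\operatorname{diag}\big(d_i/(1+d_i)\big)$.

In both cases define
$$\Theta=\gamma\,(L^\top KL)^{-1/2}\big(D^{-1}-L^\top ML\big)(L^\top KL)^{-1/2},$$
and let $\theta_1\le\dots\le\theta_r$ be its $r$ largest eigenvalues. Let $\tilde\mu_j$ and $\tilde\xi_j$ be defined from $Y$ as $\mu_j$ and $\xi_j$ are from $X$.

**Theorem 2.4.** *Suppose that Assumptions 1.1 and 2.1 hold and that each $\theta_i$ converges in $[-\infty,\infty]$. Let $r_+$ be the number of limits equal to $-\infty$, and let $\Theta_0$ be the diagonal matrix of the finite limits.*

*(a) For $j\le r_+$, $(\tilde\mu_j-E^2)/\gamma\to+\infty$ in probability. Jointly over finitely many $j\ge1$,*
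$$\frac{\tilde\mu_{r_++j}-E^2}{2E\gamma}\Longrightarrow \mathfrak a_j^{\Theta_0}:=\sup\Big\{\zeta:\ \#\{i:\mathfrak a_i>\zeta\}+\operatorname{ind}\big(\Theta_0-\mathcal G(\zeta)\big)\ge j\Big\}.$$
*Here $\mathcal G$ has the size of $\Theta_0$. If there is no finite limit, then $\mathfrak a_j^{\Theta_0}=\mathfrak a_j$.*

*(b) In model (F), suppose that exactly one limit $\theta$ is finite, and let $o$ be the corresponding unit eigenvector of $\Theta$. Let $w$ be a deterministic unit vector such that*
$$n^{1/3}\gamma^2\big\langle w,ML(L^\top KL)^{-1/2}o\big\rangle^2\to\varkappa .$$
*Then, jointly with (a), $\ n^{1/3}\langle w,\tilde\xi_{r_++j}\rangle^2\Longrightarrow \varkappa/|\mathcal G'(\mathfrak a_j^{\theta})|$.*

**Remark 2.5.** The limits are those found for Gaussian white noise in [7, 9, 11]. Two matters are left open. We do not treat the fluctuations of the $r_+$ outliers, which are studied in [6] for independent data. We also do not know whether the nuclear norm bounds in Assumption 1.1(iii) are needed for non-Gaussian data.

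### 2.2. Proof strategy and novelties

The usual route to edge universality begins with an optimal local law. None is available under Assumption 1.1, and the proof avoids needing one.

First, a Gaussian matrix satisfying (ii) contains an i.i.d. Gaussian component of order one. Conditioning on the remainder is an idea that goes back to Johansson [19]. We show that the conditional edge depends on the remainder only through its resolvent at a macroscopic distance from its spectrum. There the estimates of [5] are precise enough, and they need no decay of correlations.

Second, we analyze the conditional signal-plus-noise model. Its Tracy–Widom law is known [15, 32], but we also need the eigenvectors and the constant term in (2.6). We use a diagram expansion in the tradition of [18, 27, 29], with the pruning of [12].

Third, we pass to non-Gaussian data by a Green function comparison at real spectral parameters. As in the good configurations of Tao and Vu [30], the required bounds are built into the test function. Here they are needed only for the Gaussian model. One third-cumulant term cannot be bounded directly, and we cancel it by a matrix-valued drift. A scalar correction in a similar spirit appears in [23].

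## 3. Statistical inference for the number of factors

Consider model (F). Random factors independent of $X$ are covered by conditioning. Suppose that no spike is critical, that is, every $\theta_i$ tends to $-\infty$ or to $+\infty$. Then $r_+$ is the number of factors that separate from the noise. Since $M\succeq E^{-1}I$, we have $r_+=r$ whenever $d_r\ge(1+\tau)E$, however strong the factors are.

To test $r_+=r_0$ against $r_0<r_+\le r_1$, use the gap ratio proposed by Onatski [28]:
$$\mathbb T=\max_{r_0<i\le r_1}\frac{\tilde\mu_i-\tilde\mu_{i+1}}{\tilde\mu_{i+1}-\tilde\mu_{i+2}} .$$

**Corollary 3.1.** *Under the assumptions of Theorem 2.4, with no critical spike, the null hypothesis implies*
$$\mathbb T\Longrightarrow\max_{1\le i\le r_1-r_0}\frac{\mathfrak a_i-\mathfrak a_{i+1}}{\mathfrak a_{i+1}-\mathfrak a_{i+2}} .$$
*Under the alternative, $\mathbb T\to\infty$ in probability.*

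*Proof.* The constants $E$ and $\gamma$ cancel in each ratio, and the $\mathfrak a_i$ are almost surely distinct. This gives the null limit. Under the alternative, the ratio with $i=r_+$ diverges by Theorem 2.4(a). ∎

The critical values can be tabulated from the GOE. Neither the serial nor the cross-sectional correlations have to be estimated.

## 4. Preliminaries

### 4.1. Results from the literature

For a centered Gaussian matrix $H=\sum_i g_iA_i$, let $H_{\rm free}=\sum_iA_i\otimes s_i$, where the $s_i$ are free standard semicircular variables. Let $\mathsf E$ be the partial trace over the second factor.

**Lemma 4.1** ([24]; [5, Theorems 2.8 and 2.10]). *The largest spectral value of $H_{\rm free}$ is given by (2.1), and $M(z)=\mathsf E(z-H_{\rm free})^{-1}$ solves (2.2). Suppose that $N\asymp n$, $\|\mathbb EH^2\|\lesssim1$, and $\operatorname{Var}\operatorname{tr}(BH)\lesssim\|B\|_F^2/n$ for all $B$. Then $\|H\|\le\|H_{\rm free}\|+o(1)$ with probability tending to one, and*
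$$\|\mathbb E(z-H)^{-1}-M(z)\|\lesssim n^{-1}|\operatorname{Im}z|^{-5}.$$

By the Helffer–Sjöstrand formula, it follows that
$$\|\mathbb Ef(H)-\mathsf Ef(H_{\rm free})\|\lesssim n^{-1}\tag{4.1}$$
for smooth compactly supported $f$, with a constant depending on finitely many derivatives.

We also use the white case [20, 29]. For a square matrix with i.i.d. $\mathcal N(0,1)$ entries, the largest eigenvalues $\lambda_j$ of $H$ satisfy $\big(N^{2/3}(\lambda_j-2)\big)_j\Rightarrow(\mathfrak a_j)_j$.

### 4.2. The deterministic edge

The quantities in (2.1)–(2.3) depend only on the covariance of $X$. A Gaussian matrix with this covariance is a sum of independent Gaussian matrices, one of which has i.i.d. $\mathcal N(0,\tau/2)$ entries. Write its linearization as $H_0+W$, where the nonzero entries of $W$ have variance $\sigma^2=\tau/(2n)$.

Let $\mathcal S_0,E_0,M_0$ be associated with $H_0$. On block diagonal matrices, $\mathcal S=\mathcal S_0+\mathcal T$, where
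$$\mathcal T(R)=\sigma^2\big(\operatorname{tr}(P_2R)P_1+\operatorname{tr}(P_1R)P_2\big).$$
Assumption 1.1(ii) gives
$$\mathcal S(R)\asymp\mathcal T(R)\quad\text{for block diagonal }R\succeq0.\tag{4.2}$$
In particular $E\asymp1$. Also $M(z)\succeq z^{-1}I$ by (2.2).

For positive $\omega=\omega_1P_1+\omega_2P_2$, put $x=\omega_1\omega_2$ and $D_\omega=x^{-1/4}\omega^{1/2}$. If $x>E_0^2$, define
$$M_0(\omega)=D_\omega^{-1}M_0(\sqrt x)D_\omega^{-1}=\mathsf E(\omega-H_{0,\rm free})^{-1}.$$
This matrix solves $M_0(\omega)^{-1}=\omega-\mathcal S_0(M_0(\omega))$. Finally, set
$$h_\alpha(x)=\sigma^2x^{-1/2}\operatorname{tr}P_\alpha M_0(\sqrt x),\qquad \varphi(x)=x(1+h_1(x))(1+h_2(x)).$$

**Lemma 4.2.** *The function $\varphi$ has a critical point $x_*\in[E_0^2+c,C]$, with $\varphi''(x_*)\asymp1$ and $\varphi(x_*)=E^2$. For $z\ge E$,*
$$M(z)=M_0(\omega(z)),\qquad \omega_1=\frac z{1+h_2(x)},\qquad\omega_2=\frac z{1+h_1(x)},\tag{4.3}$$
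*where $x\ge x_*$ solves $\varphi(x)=z^2$. Both $\omega$ and $M$ are analytic in $\sqrt{z-E}$, and*
$$\omega(E+\gamma s)=\omega(E)+\sqrt s\,\eta+O(\gamma s),\qquad M(E+\gamma s)=M-\frac{\sqrt s}{\gamma}K+O(\gamma s).\tag{4.4}$$
*Here $\eta=\eta_1P_1+\eta_2P_2\asymp n^{-1/3}I$, $K\asymp I/n$, $\gamma\asymp n^{-2/3}$, and (2.3) holds.*

*Proof.* For $E<z\le E+1$, put $\omega(z)=z-\mathcal T(M(z))$. Then $\omega=M(z)^{-1}+\mathcal S_0(M(z))\asymp I$. The matrix $R=-M'(z)\succ0$ satisfies
$$R=M(z)\big(I+\mathcal S(R)\big)M(z).\tag{4.5}$$
By (4.2) and Assumption 2.1, each block of $R$ is comparable to one plus the normalized trace of the other block. Hence $\bar R=R/\|R\|\asymp I$.

Let $Z=M(z)+\epsilon\bar R$. For a small constant $\epsilon$, (4.5) gives
$$Z^{-1}+\mathcal S_0(Z)\preceq\omega-\epsilon\mathcal T(\bar R)+C\epsilon^2I\preceq\omega-cI.$$
Using $D_\omega ZD_\omega$ in the variational formula for $E_0$, we get $x(z):=\omega_1\omega_2\ge E_0^2+c$. Since $\omega(z)$ is increasing, this holds for all $z>E$.

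The identity $M(z)=M_0(\omega(z))$ holds for large $z$, by uniqueness of the small solution. It extends to $z>E$ by analyticity. Taking block traces gives (4.3) and $\varphi(x(z))=z^2$.

Let $x_*=x(E+)$, so that $\varphi'(x_*)\ge0$. If this derivative were positive, (4.3) would give a positive definite solution of (2.2) at some $z<E$. That contradicts (2.1). Hence $\varphi'(x_*)=0$.

Each $h_\alpha$ is the Stieltjes transform of a measure on $[0,E_0^2]$ of mass $\asymp1$. Thus $h_\alpha$ and $xh_\alpha$ are positive, nonincreasing and convex. It follows that $\varphi$ is convex, with $\varphi''\asymp1$ on $[x_*,C]$. Therefore $x$, $\omega_1$ and $\omega_2$ are analytic in $\sqrt{z-E}$, with derivatives $\asymp1$.

Consequently $M(z)=M-\sqrt{z-E}\,K^\circ+O(z-E)$ with $K^\circ\asymp I$. Setting $K=K^\circ/\operatorname{tr}K^\circ$ and $\gamma=(\operatorname{tr}K^\circ)^{-2/3}$ gives (4.4).

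Let $K_2$ be the coefficient of $s$ in $M(E+\gamma s)$. The terms of orders $\sqrt s$ and $s$ in (2.2) read
$$M^{-1}KM^{-1}=\mathcal S(K),\qquad \gamma^{-2}(M^{-1}K)^2M^{-1}-M^{-1}K_2M^{-1}=\gamma I-\mathcal S(K_2).$$
Multiply the second identity by $K$ and take the trace. The $K_2$ terms cancel because $\mathcal S$ is self-adjoint, which gives (2.3).

By (4.2), every nonzero positive semidefinite block diagonal solution of $K=M\mathcal S(K)M$ is definite. Subtracting the largest possible multiple of one solution from another proves uniqueness. ∎

*Proof of Proposition 2.2.* Let $E<z\le E+1$. Taking block traces in (4.5) and using (4.2) gives
$$\operatorname{tr}P_1M(z)^2\cdot\operatorname{tr}P_2M(z)^2\lesssim n^2 .$$
Since $M(z)\succeq z^{-1}I$, we obtain $\operatorname{tr}M(z)^2\le C_0n$, without using Assumption 2.1.

Suppose that a block of $\mathcal S(M(z))$ has more than $4C_0\epsilon^2n$ eigenvalues within $\epsilon$ of its largest one. By (2.2), the corresponding block of $M(z)$ then has norm at most $1/\epsilon$. It remains to find such a constant $\epsilon$.

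Under stationarity, the block is a Toeplitz matrix with a uniformly Lipschitz symbol. Its eigenvalues do not exceed the maximum of the symbol, and it differs from the associated circulant by $O(1)$ in Frobenius norm. So at least $c\epsilon n$ eigenvalues lie within $\epsilon$ of the largest, for fixed small $\epsilon$ and large $n$. For i.i.d. groups, every eigenvalue has multiplicity at least $cp$. In case (b), all eigenvalues of a block lie in an interval of length $O(c_0)$. ∎

## 5. Gaussian data

An *observable* is a deterministic matrix $B$ that equals either $I$ or $uu^\top$ with $\|u\|^2\lesssim n$. Let $\lambda_j$ and $\xi_j$, $j\le N$, be all the eigenvalues and eigenvectors of $H$. Put
$$\zeta_j=\frac{\lambda_j-E}{\gamma},\qquad \pi_B=\sum_j\langle\xi_j,B\xi_j\rangle\delta_{\zeta_j},\qquad y_B(s)=\gamma\operatorname{tr}B\big(G(E+\gamma s)-M\big).$$
We say that *the edge measures converge* if, for the vague topology on $\mathbb R$,
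$$\Big(\sum_j\delta_{\zeta_j},\ \sum_jU^\top\xi_j\xi_j^\top U\,\delta_{\zeta_j}\Big)\Longrightarrow\Big(\sum_j\delta_{\mathfrak a_j},\ \sum_jg_jg_j^\top\delta_{\mathfrak a_j}\Big).\tag{5.1}$$

Consider first $H=V+W$, where $V$ is deterministic and off-diagonal and $\sigma^2\asymp1/n$. Define $\hat h_\alpha$ and $\hat\varphi$ as in Section 4.2, with $(\sqrt x-V)^{-1}$ in place of $M_0(\sqrt x)$. Call $V$ *regular* if $\hat\varphi$ has a critical point in $[\|V\|^2+c,C]$.

For regular $V$, (4.3) and (4.4) define $\hat E,\hat\omega,\hat\eta,\hat\gamma,\hat K$ and $\hat M(z)=(\hat\omega(z)-V)^{-1}$. This matrix solves $\hat M(z)^{-1}=z-V-\mathcal T(\hat M(z))$. The calculation in Lemma 4.2 gives, at the edge,
$$\hat K=\hat\gamma\hat M\hat\eta\hat M,\qquad \operatorname{tr}(\hat\eta\hat M)^3=1,\qquad \hat\eta_1+\hat\eta_2=\sigma^2/\hat\gamma .\tag{5.2}$$
The last identity is the coefficient of $\sqrt s$ in $\hat\omega=z-\mathcal T(\hat M(z))$.

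**Proposition 5.1.** *Let $V$ be regular, and write $z(s)=\hat E+\hat\gamma s$. For $1\le s\le1/\hat\gamma$, every observable $B$ and every fixed $m$,*
$$\mathbb P(\|H\|>z(s))\le Ce^{-cs},\tag{5.3}$$
$$\Big\|\mathbf 1\{\|H\|\le z(s-\tfrac12)\}\ \hat\gamma\operatorname{tr}B\big(G(z(s))-\hat M(z(s))\big)\Big\|_{L^m}\le C_ms^{-1/4}.\tag{5.4}$$
*If $U^\top\hat KU\to I_q$, then the edge measures defined with $\hat E$ and $\hat\gamma$ converge.*

The proof is in Appendix A. We deduce the general Gaussian case, allowing a small mean for later use.

**Proposition 5.2.** *Let $H=H_0+W+\Xi$, where $\Xi$ is deterministic and off-diagonal with $\|\Xi\|\lesssim n^{-1/2}$. Then the edge measures converge. For fixed $s\ge3$ and $\epsilon>0$,*
$$\limsup_n\mathbb P\big(\|H\|>E+\gamma(s-1)\big)\le Ce^{-cs},\tag{5.5}$$
$$\limsup_n\mathbb P\big(|y_B(s)+\sqrt s\operatorname{tr}BK|>\epsilon\big)\le C(e^{-cs}+\epsilon^{-2}s^{-1/2}),\tag{5.6}$$
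*where $C$ and $c$ do not depend on $s$ or $\epsilon$. Further, let $\mathcal V$ be a deterministic set of at most $n^C$ unit vectors. For fixed $\delta>0$ and $s'\ge s$,*
$$\mathbb P\Big(\|H\|\le E+\gamma(s-1),\ \max_{u,v\in\mathcal V}|\langle u,(G(E+\gamma s')-M)v\rangle|>n^{-1/3+\delta}\Big)\to0.\tag{5.7}$$

*Proof.* Let $V=H_0+\Xi$. By Lemma 4.1, $\|V\|\le E_0+o(1)$ with probability tending to one.

Let $f$ be smooth and compactly supported. The function $t\mapsto\mathbb E\operatorname{tr}P_\alpha f(H_0+t\Xi)$ is even. Indeed, conjugation by $P_1-P_2$ changes the sign of every off-diagonal matrix, and $H_0$ has a symmetric law. The second derivative of this function is $O(n\|\Xi\|^2)=O(1)$. Also, $\|f(V)-f(H_0)\|\lesssim n^{-1/2}$.

As functions of the underlying standard Gaussian vector, $\operatorname{tr}P_\alpha f(V)$ and $\langle u,f(V)v\rangle$ have Lipschitz constants $O(1)$ and $O(n^{-1/2})$. Gaussian concentration and (4.1) therefore give, for any $\delta'>0$ and with overwhelming probability,
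$$\big|\operatorname{tr}P_\alpha\big(f(V)-\mathsf Ef(H_{0,\rm free})\big)\big|\le n^{\delta'},\qquad \big|\big\langle u,\big(f(V)-\mathsf Ef(H_{0,\rm free})\big)v\big\rangle\big|\le n^{-1/2+\delta'}.$$

Apply this to functions equal to $(\sqrt x-\lambda)^{-k}$ near $[-E_0,E_0]$, for $x$ in a fine net around $x_*$. We find that $\hat\varphi-\varphi$ and its first two derivatives are $O(n^{-1+\delta'})$ near $x_*$. Since $\varphi''\asymp1$, the matrix $V$ is regular with probability tending to one. Its critical point is $x_*+O(n^{-1+\delta'})$.

It follows that
$$\hat E-E=O(n^{-1+\delta'}),\qquad \hat\gamma/\gamma\to1,\qquad \operatorname{tr}(\hat M-M)=O(n^{\delta'}).$$
Likewise, simultaneously for polynomially many unit vectors,
$$\langle u,(\hat M-M)v\rangle=O(n^{-1/2+\delta'}),\qquad\langle u,(\hat K-K)v\rangle=o(1/n).$$

Now apply Proposition 5.1 conditionally on $V$, and use (4.4). This gives (5.1), (5.5) and (5.6). For (5.7), take $B=nuu^\top$ in (5.4), polarize, and use a union bound with $m$ large. ∎

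## 6. Proofs of Theorems 2.3 and 2.4

Return to model (1.1). Let $A_a$ be the linearization of $\Phi_a$, including the factor $n^{-1/2}$. Put $\kappa_a=\mathbb E\varepsilon_a^3$ and
$$\Xi=\sum_a\kappa_aA_aMA_aMA_a .$$
Assumption 1.1(ii) implies
$$\sum_a\langle u,A_av\rangle^2\lesssim\frac{\|u\|^2\|v\|^2}n,\qquad\sum_a\|A_au\|^2\lesssim\|u\|^2,\qquad\|A_a\|_F^2\lesssim\frac1n .\tag{6.1}$$
Hence $\|\Xi\|\lesssim n^{-1/2}$. Since $M$ is block diagonal, $\Xi$ is off-diagonal. Let $H^\flat$ be Gaussian with mean $\Xi$ and the covariance of $H$. Proposition 5.2 applies to $H^\flat$.

**Proposition 6.1.** *Fix $s_0\ge3$, points $s_1,\dots,s_k\ge s_0$, and observables $B_1,\dots,B_k$. Let $\mathbf y=(y_{B_i}(s_i))_{i\le k}$, and let $\phi$ be bounded and smooth with bounded derivatives. Then*
$$\limsup_n\mathbb P(\|H\|\ge E+\gamma s_0)\le Ce^{-cs_0},$$
$$\limsup_n\big|\mathbb E\phi(\mathbf y(H))-\mathbb E\phi(\mathbf y(H^\flat))\big|\le C\|\phi\|_\infty e^{-cs_0},$$
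*where $C$ and $c$ depend only on the constants in the assumptions.*

The proof is in Appendix B.

*Proof of Theorem 2.3.* We use the observables $I$ and $Uxx^\top U^\top$, with $x\in\mathbb R^q$ fixed. By Proposition 6.1, (5.5) and (5.6) hold for $H$, with different constants. We shall also use the identity
$$y_B(s)-y_B(s')=(s'-s)\int\frac{\pi_B(d\zeta)}{(s-\zeta)(s'-\zeta)}.\tag{6.2}$$

*Step 1: the edge measures.* Let $f$ be continuous with compact support, and take $s_0$ large and to the right of the support. By the Stone–Weierstrass theorem, the functions $(s_0+2-\zeta)/(s-\zeta)$ with $s>s_0+1$ span a dense subspace of $C[-\infty,s_0]$. So, for every $\epsilon>0$, there is a finite sum such that
$$\Big|f(\zeta)-\sum_i\frac{c_i}{(s_0+1-\zeta)(s_i-\zeta)}\Big|\le\frac{\epsilon}{(s_0+1-\zeta)(s_0+2-\zeta)},\qquad\zeta\le s_0 .$$

On the event $\|H\|<E+\gamma s_0$, it follows from (6.2) that $\int f\,d\pi_B$ is a fixed linear combination of values of $y_B$, up to an error of at most
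$$\epsilon\,\big[y_B(s_0+1)-y_B(s_0+2)\big].$$
By (5.6), the bracket is bounded in probability outside an event of probability $Ce^{-cs_0}$. The same holds for $H^\flat$.

Apply Proposition 6.1 to finitely many such integrals. Then let $n\to\infty$, $\epsilon\to0$ and $s_0\to\infty$, in that order. This transfers (5.1) from $H^\flat$ to $H$.

The Airy$_1$ points are simple, and $\zeta_1$ is tight from above. Since $\mu_j=\lambda_j^2$ for the leading indices, (2.5) follows.

*Step 2: the Green function.* On the event $\zeta_1<R$, (6.2) gives
$$\int_{-\infty}^{-R}\zeta^{-2}\,\pi_B(d\zeta)\le\frac6R\big[y_B(R)-y_B(2R)\big].$$
By (5.6), the right side tends to zero in probability as $n\to\infty$ and then $R\to\infty$. Hence the differences $\mathcal G_n(\mathrm i)-\mathcal G_n(s)$ converge, jointly with (2.5), to the corresponding series in (2.4).

Again by (5.6), $\mathcal G_n(s)+\sqrt sI$ tends to zero in probability as $n\to\infty$ and then $s\to\infty$. Thus the bracket in (2.4) is Cauchy in probability, and $\mathcal G_n(\mathrm i)\Rightarrow\mathcal G(\mathrm i)$ jointly with (2.5).

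Take a Skorokhod coupling. The convergence of
$$-\operatorname{Im}\mathcal G_n(\mathrm i)=\sum_j\frac{U^\top\xi_j\xi_j^\top U}{1+\zeta_j^2}$$
makes the tails of these series uniformly small. This gives (2.6). ∎

*Proof of Theorem 2.4.* Let $O$ be an orthogonal matrix diagonalizing $\Theta$, and put $U=L(L^\top KL)^{-1/2}O$. Then $U^\top KU=I$. We work in the coupling of Theorem 2.3.

In model (F), compute the inertia of $\begin{pmatrix}z-H&L\\L^\top&D^{-1}\end{pmatrix}$ by both Schur complements. With $z=E+\gamma\zeta$, this gives
$$\#\{j:\tilde\mu_j>z^2\}=\#\{j:\zeta_j>\zeta\}+\operatorname{ind}\big(O^\top\Theta O-\mathcal G_n(\zeta)\big)-\operatorname{ind}D.\tag{6.3}$$
Here $\operatorname{ind}D=r$. Since $M\succeq cI$, the $r$ smallest eigenvalues of $\Theta$ tend to $-\infty$.

In model (C), $z$ minus the linearization of $Y$ is congruent to $z-H-(z/E)LDL^\top$. So (6.3) holds with $\operatorname{ind}D=0$ and an error $O(n^{-1/3})$ in $\Theta$.

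On $(\mathfrak a_1,\infty)$ the function $\mathcal G$ is decreasing and tends to $-\infty$. Hence the meromorphic function $\det(\Theta_0-\mathcal G)$ has isolated zeros. Away from these zeros and from the $\mathfrak a_j$, take the Schur complement in (6.3) with respect to the diverging diagonal entries. The right side of (6.3) then converges to
$$r_++\#\{j:\mathfrak a_j>\zeta\}+\operatorname{ind}(\Theta_0-\mathcal G(\zeta)).$$
The counting functions are monotone, so (a) follows.

For (b), the points $\mathfrak a_j^\theta$ solve $\mathcal G(\zeta)=\theta$ and strictly interlace the poles. Let $E+\gamma\zeta$ be the corresponding eigenvalue of $H+LDL^\top$. Its eigenvector is proportional to $G(E+\gamma\zeta)Ux$, where $x$ is a unit null vector of $O^\top\Theta O-\mathcal G_n(\zeta)$.

All other diagonal entries diverge, so $Ox\mp o\to0$. Moreover,
$$\|G(E+\gamma\zeta)Ux\|^2=-\gamma^{-2}x^\top\mathcal G_n'(\zeta)x .$$
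Enlarge $U$ by one column so that its span contains $w$. Then (2.6) gives
$$\langle w,G(E+\gamma\zeta)Ux\rangle=\langle w,MUx\rangle+O(n^{1/6}).$$
Since $\|U\|\asymp\sqrt n$ and $n^{4/3}\gamma^2\asymp1$, these relations prove (b). ∎

## Appendix A. Proof of Proposition 5.1

We drop the hats. The law of $W$ is invariant under block orthogonal conjugation. By the singular value decomposition, we may therefore assume that $V$ has nonnegative entries.

Write $M(z)=\sum_km_kz^{-k-1}$. The equation $M(z)^{-1}=z-V-\mathcal T(M(z))$ shows that the $m_k$ have nonnegative entries. By Pringsheim's theorem, the series converges for $z>E$.

Each $uu^\top$ is a difference of two entrywise nonnegative symmetric matrices of rank at most two and norm $O(\|u\|^2)$. The expressions below are multilinear in the observables. When positivity is needed, we replace the observables by these pieces.

### A.1. The diagram expansion

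Put $t_k(B)=\gamma\operatorname{tr}B(H^k-m_k)$. Expand each $\operatorname{tr}B_iH^{k_i}$, $i\le m$, into words in $V$ and $W$. Draw a word as a polygon whose sides are the letters $W$ and whose corners carry powers of $V$. One *marked* corner also carries $\gamma B_i$.

The covariance of $W$ is
$$\mathbb EW_{ij}W_{kl}=\sigma^2\sum_{\alpha\ne\beta}\big[(P_\alpha)_{ik}(P_\beta)_{jl}+(P_\alpha)_{il}(P_\beta)_{jk}\big].$$
Wick's formula therefore glues the sides in pairs, in either orientation, and gives opposite types $\alpha,\beta\in\{1,2\}$ to the two ends of each edge. The result is a ribbon graph with $m$ rooted faces, possibly disconnected or nonorientable. Each edge has weight $\sigma^2$. Each vertex has as weight the trace of the product of its corners, separated by the projections $P_\alpha$ of its half-edges.

Call a vertex marked if it has a marked corner. Delete unmarked leaves repeatedly. Summing over the deleted trees replaces each corner of face $i$ by $M(z_i)$, and the marked corner by $\gamma M(z_i)B_iM(z_i)$. A face that shrinks to an isolated vertex contributes $\gamma\operatorname{tr}B_iM(z_i)$. This is exactly the term subtracted in $t_k$.

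Next, merge edges across unmarked vertices of degree two. What remains is a *scheme*: it has no isolated vertex, and its unmarked vertices have degree at least three. Since the faces are rooted, a gluing is recovered uniquely from its scheme, the chain lengths, and the deleted trees. As formal power series,
$$\mathbb E\prod_{i=1}^m\sum_kz_i^{-k-1}t_k(B_i)=\sum_{\Gamma}\mathrm{Val}_\Gamma(z_1,\dots,z_m),\tag{A.1}$$
where the sum is over schemes.

To compute $\mathrm{Val}_\Gamma$, multiply the vertex traces and the edge factors, and sum over the types of the half-edges. An edge between faces with parameters $z$ and $z'$ has the $2\times2$ factor
$$\Pi=\sigma^2\sum_{k\ge0}(JT)^kJ,\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad T_{\alpha\beta}=\sigma^2\operatorname{tr}P_\alpha M(z)P_\beta M(z').$$
For entrywise nonnegative $B_i$, every $\mathrm{Val}_\Gamma$ has nonnegative coefficients.

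### A.2. The value of a scheme

Regard $\Delta=(\omega(z')-\omega(z))/(z'-z)$ as a positive vector in $\mathbb R^2$; it is the derivative if $z=z'$. The resolvent identity and $\omega=z-\mathcal T(M(z))$ give
$$(I-JT)\Delta=\mathbf 1 .$$
Thus the series for $\Pi$ converges, $\Pi=\sigma^2(J-T)^{-1}$, and $\Pi\mathbf 1=\sigma^2\Delta$. In particular, at $z=z'=z(s)$ with $1\le s\lesssim1/\gamma$,
$$0\le\Pi_{\alpha\beta}\lesssim n^{-2/3}s^{-1/2}.\tag{A.2}$$

The symmetric matrix $J-T$ has trace at most $-c$. Its inverse is therefore a symmetric matrix of rank one, plus $O(1)$. Together with $\Pi\mathbf 1=\sigma^2\Delta$, (4.4) and (5.2), this gives, for fixed $s,s'>0$,
$$\Pi_{\alpha\beta}\big(z(s),z(s')\big)=(1+o(1))\frac{\eta_\alpha\eta_\beta}{\sqrt s+\sqrt{s'}}.\tag{A.3}$$

Move a factor $n^{-1/3}$ from each edge to each of its ends. An unmarked vertex of degree $d$ then has weight at most $C^dn^{-(d-3)/3}$. A vertex of degree $d$ with $j\ge1$ marked corners has weight at most $C^dn^{-(d-j)/3}$. To see the latter, note that a low rank mark has norm $\lesssim\gamma n\asymp n^{1/3}$ and removes the factor $n$ coming from the trace. If all marks equal $I$, the trace is at most $C^dn\gamma^j\le C^dn^{j/3}$.

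Suppose that $\Gamma$ has $e$ edges and $v$ unmarked vertices, and put $\ell=e-v$. Counting corners gives $3v+m\le2e$. Hence $e\le3\ell$ and $\ell\ge m/2$. Since $n^{-1/3}\lesssim s^{-1/2}$, (A.2) yields
$$|\mathrm{Val}_\Gamma(z(s),\dots,z(s))|\le C^\ell s^{-(3\ell-m)/2},\qquad1\le s\lesssim1/\gamma.\tag{A.4}$$

For fixed $s_1,\dots,s_m>0$, (A.3) and (5.2) give
$$\mathrm{Val}_\Gamma(z(s_1),\dots,z(s_m))=\prod_{\text{edges}}\frac1{\sqrt{s_i}+\sqrt{s_j}}\prod_{\text{vertices}}\mathsf v+o(1),\tag{A.5}$$
where $i$ and $j$ are the faces adjacent to the edge. The vertex factor $\mathsf v$ is:

- $1$ at an unmarked vertex of degree three;
- $\operatorname{tr}(B_{i_1}K\cdots B_{i_d}K)$ at a vertex all of whose corners are marked;
- $0$ at every other vertex.

For fixed $m$, there are at most $C^\ell\ell!$ schemes with a given $\ell$. Indeed, label the unmarked vertices. There are at most $C^e$ choices for the degrees and the marks, and at most $4^ee!$ ways to pair and twist the half-edges. Rooted faces exclude automorphisms, so each scheme is counted at least $v!$ times. Finally, $e!/v!\le2^e\ell!$.

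### A.3. Moment bounds

Fix $T$ and an even $m$, and let $0\le s\le1/\gamma$. We claim that whenever $|f_k|\le z(s)^{-k-1}\mathbf 1\{k\le T/\gamma\}$,
$$\mathbb E\Big(\sum_kf_kt_k(B)\Big)^m\le C_{m,T}(1+s)^{-m/4}.\tag{A.6}$$

Only schemes with $\ell\le e\le mT/\gamma$ contribute. For such a scheme put $s'=\max(s,\ell)$. By positivity, its contribution is at most $e^{C\ell}$ times its value at $z(s')$. By (A.4), the sum over schemes is at most
$$(1+s)^{-m/4}\sum_{\ell\ge m/2}C^\ell\,\ell!\,\ell^{-3\ell/2+3m/4},$$
and this series converges. This proves (A.6). The same bound dominates the sum over schemes for mixed moments.

Differentiating the series for $M(z)$ at $z(1)$ gives, for each fixed $t>0$,
$$\sum_{k\ge t/\gamma}\gamma|\operatorname{tr}Bm_k|\,z(1)^{-k-1}\lesssim\gamma^2n\|M'(z(1))\|\lesssim1.\tag{A.7}$$

Let $k\asymp1/\gamma$ be even. For real $x$, the power $x^k$ is at most $C\gamma$ times the sum of $x^j$ over even $j\in[k/2,2k]$. So (A.6) and (A.7) show that
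$$Z_B(k):=\operatorname{tr}B(H/E)^k\quad\text{is bounded in every }L^m.\tag{A.8}$$
Markov's inequality with $B=I$ gives (5.3).

For (5.4), take an even $k\sim1/\gamma$ and write, with $z=z(s)$,
$$\gamma\operatorname{tr}B(G(z)-M(z))=\sum_{j<k}\frac{t_j(B)}{z^{j+1}}+\gamma\operatorname{tr}B(H/z)^kG(z)-\sum_{j\ge k}\frac{\gamma\operatorname{tr}Bm_j}{z^{j+1}}.$$
The first term is controlled by (A.6). On the event in (5.4), the second is at most $Ce^{-cs}Z_B(k)$. The third is $O(e^{-cs})$ by (A.7). This proves (5.4).

### A.4. Identification of the limit

Take the observables $I$ and $Uxx^\top U^\top$. For $\psi\in C_c^1(0,\infty)$, set
$$Y_B(\psi)=\sum_k\psi(\gamma k/E)\,E^{-k-1}\gamma\operatorname{tr}BH^k .$$
We first show that the mixed moments of these variables have limits that do not depend on the model.

Divide the coefficients of $\mathrm{Val}_\Gamma$ by $\prod_iE^{k_i+1}$, and place them at the points $(\gamma k_i/E)_{i\le m}$. For the nonnegative pieces of the observables, this defines positive measures. By (A.5), their Laplace transforms converge along subsequences, so the measures converge vaguely. After the pieces are recombined, the limit depends only on the limits of $\operatorname{tr}(B_{i_1}K\cdots B_{i_d}K)$. These are determined by the vectors $x$, since $U^\top KU\to I$, $\operatorname{tr}K=1$ and $\|K\|\to0$.

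The subtracted terms $\gamma\operatorname{tr}Bm_k$ are handled in the same way, after weighting the measure by its position. By (4.4), the resulting Laplace transform is $\operatorname{tr}(BK)/(2\sqrt s)+o(1)$. The domination in Section A.3 allows us to sum over schemes, which proves the assertion.

Next, we have
$$Y_B(\psi)=\sum_j\langle\xi_j,B\xi_j\rangle F_n(\lambda_j),\qquad F_n(\lambda)=\frac\gamma E\sum_k\psi(\gamma k/E)(\lambda/E)^k .$$
Locally uniformly in $\zeta$, $F_n(E+\gamma\zeta)\to\int\psi(t)e^{t\zeta}dt$.

Choose even $k_\pm\asymp1/\gamma$ with $\gamma k_-/E$ strictly to the left of the support of $\psi$ and $\gamma k_+/E$ strictly to the right. Put $\chi_n(\lambda)=(\lambda/E)^{k_-}+(\lambda/E)^{k_+}$. For fixed $R$, if $\lambda\ge0$ and $|\lambda-E|\ge\gamma R$, then $|F_n|\le Ce^{-cR}\chi_n$. If $\lambda<0$, summation by parts gives $|F_n|\le C\gamma\chi_n$.

By (A.8), these two regions are negligible in every $L^m$, and the measures $\pi_B$ are vaguely tight. Consequently, for any subsequential limit, the Laplace transforms of the positive measures
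$$\mathbb E[\pi_{B_1}\otimes\dots\otimes\pi_{B_m}]$$
on $(0,\infty)^m$ do not depend on the model. Neither, then, do these measures.

It remains to evaluate them in one case. Take $V=0$, $p=n$ and $\sigma^2=1/n$, so that $E=2$, $K=I/N$ and $\gamma=N^{-2/3}$. Let the columns of $U$ lie in the first block. The left singular vectors are Haar distributed and independent of the singular values. So (5.1) holds in this case, by the result quoted in Section 4.1.

The Airy$_1$ process is Pfaffian with a locally bounded kernel. By Hadamard's inequality, its counts on bounded intervals have all exponential moments. The sums of $\langle x,g_j\rangle^2$ over such intervals therefore have a finite exponential moment. Hence the limit in (5.1) is determined by its moment measures, and every subsequential limit coincides with it. ∎

## Appendix B. Proof of Proposition 6.1

### B.1. The test function

Fix $\delta>0$ much smaller than $\tau$, and put $\Lambda=n^{-1/3+\delta}$. Let $\mathcal V$ consist of the standard basis, the normalized vectors defining the $B_i$, and orthonormal eigenbases of all the matrices $A_a$ and $A_aMA_a$. Then $|\mathcal V|\le n^C$.

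For $\iota=(u,v,s)$ with $u,v\in\mathcal V$ and $s\in\{s_0,\dots,s_k\}$, define
$$T_\iota=\Lambda^{-1}\langle u,(G(E+\gamma s)-M)v\rangle .$$
Each coordinate of $\mathbf y$ is a linear combination of the $T_\iota$, with coefficients of total absolute value $O(n^\delta)$.

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a large fixed integer $b$, set
$$\mathfrak F(\mathbf T)=\chi\Big(\sum_\iota T_\iota^{2b}\Big)\phi(\mathbf y),\qquad F_\phi(H)=\mathbf 1\{\|H\|<E+\gamma s_0\}\,\mathfrak F(\mathbf T(H)).$$
On off-diagonal matrices, $F_\phi$ is smooth. Indeed, $\operatorname{tr}G(E+\gamma s_0)$ diverges at the boundary of the event, so the cutoff vanishes near it. The derivatives of $F_\phi$ of order at most four are bounded by $n^C$.

For $b$ large and $1\le j\le4$, we have, uniformly in $\mathbf T$,
$$\sum_{\iota_1,\dots,\iota_j}\ \sup_{\|\mathbf T'-\mathbf T\|_\infty\le n^{-1/8}}|\partial_{\iota_1}\cdots\partial_{\iota_j}\mathfrak F(\mathbf T')|\lesssim n^{4\delta}.\tag{B.1}$$
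The left side vanishes unless $\|\mathbf T\|_{2b}\le3$. In that case Hölder's inequality gives $\sum_\iota(|T_\iota|+n^{-1/8})^{2b-4}\lesssim n^\delta$, and (B.1) follows from the chain rule.

We shall prove that
$$\mathbb EF_\phi(H)-\mathbb EF_\phi(H^\flat)\to0.\tag{B.2}$$
This suffices. By (5.5), and by (5.7) with $\delta/2$ in place of $\delta$,
$$\mathbb EF_1(H^\flat)\ge1-Ce^{-cs_0}-o(1).$$
By (B.2), the same holds for $H$. Both assertions of the proposition then follow, because $|\phi(\mathbf y)-F_\phi|\le\|\phi\|_\infty(1-F_1)$.

### B.2. Derivative estimates

Call $H$ *good* if $\|H\|<E+\gamma s_0$ and $\max_\iota|T_\iota|\le3$. Let $\partial_a$ denote differentiation in the direction $A_a$. Put
$$\nu_a=\|A_a\|_*,\qquad f_a=\|A_a\|_F^2,\qquad\alpha_a(u)=\|A_aMu\|.$$
By Assumption 1.1(iii) and (6.1),
$$\nu_a\lesssim n^{-1/3-\tau},\qquad\sum_a\nu_a^2\lesssim n^{4/3},\qquad f_a+\alpha_a^2\lesssim\frac1n,\qquad\sum_af_a\lesssim n,\qquad\sum_a\alpha_a^2\lesssim1 .$$

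For $\iota=(u,v,s)$, let $\alpha_a=\alpha_a(u)+\alpha_a(v)$, and define the deterministic quantities
$$\beta_a=\Lambda\nu_a+\sqrt{\nu_a\alpha_a}+\Lambda^{-1}|\langle Mu,A_aMv\rangle|,\qquad \rho_a=\Lambda f_a+\Lambda^{-1}\alpha_a^2 .$$
Hölder's inequality gives $\sum_a(\nu_a\alpha_a)^{3/2}\le(\sum_a\nu_a^6)^{1/4}(\sum_a\alpha_a^2)^{3/4}\lesssim n^{-\tau}$. The other terms are bounded directly. With norms taken in the index $a$, and uniformly in $\iota$,
$$\|\beta\|_3\lesssim n^{\delta-\tau/3},\quad\|\beta\|_\infty\lesssim n^{-1/6},\quad\|\rho\|_{3/2}\lesssim n^\delta,\quad\|\rho\|_1\lesssim n^{2/3+\delta},\quad\|\rho\|_\infty\lesssim n^{-2/3}.\tag{B.3}$$

**Lemma B.1.** *At a good $H$, with $A=A_a$ and $G=G(E+\gamma s)$,*
$$|\partial_aT_\iota|\lesssim\beta_a,\qquad \frac1{j!}|\partial_a^jT_\iota|\le C(\rho_a+\beta_a^2)(C\nu_a)^{j-2}\quad(j\ge2),\tag{B.4}$$
$$\partial_a^3T_\iota=6\Lambda^{-1}\langle Gu,AMAMA\,Gv\rangle+O(\rho_a\beta_a+\beta_a^3).\tag{B.5}$$

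*Proof.* Write $G=M+G^\circ$. The entries of $G^\circ$ between vectors of $\mathcal V$ are $O(\Lambda)$. Let
$$A=\sum_kc_kx_kx_k^\top,\qquad A'=AMA=\sum_kc'_kx'_kx_k'^\top$$
be the chosen spectral decompositions. Note that $A'\succeq0$ and $\operatorname{tr}A'\lesssim f_a$.

Split $Gu=Mu+G^\circ u$ and apply the Cauchy–Schwarz inequality. This gives
$$\sum_k|c_k||\langle x_k,Gu\rangle|\lesssim\beta_a,\qquad\langle Gu,A'Gu\rangle\lesssim\Lambda\rho_a,\qquad\sum_kc_k'|\langle x_k',Gu\rangle|\lesssim\sqrt{f_a\Lambda\rho_a}\le\rho_a,$$
and likewise for $v$. For the first bound we used $\langle Mu,|A|Mu\rangle\lesssim\alpha_a$.

Now $\partial_a^jG=j!\,(GA)^jG$. The first bound, applied after splitting the two outer resolvents, proves the estimate for $\partial_aT_\iota$.

Splitting the inner resolvent gives
$$\|G^{1/2}AGu\|^2=\langle Gu,A'Gu\rangle+\langle Gu,AG^\circ AGu\rangle\lesssim\Lambda(\rho_a+\beta_a^2).$$
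Also $\|G^{1/2}AG^{1/2}\|\le\sum_k|c_k|\langle x_k,Gx_k\rangle\lesssim\nu_a$. These two estimates prove the rest of (B.4).

For (B.5), split both inner resolvents of $\langle Gu,AGAGA\,Gv\rangle$. A term with one $G^\circ$ is $O(\Lambda\beta_a\rho_a)$. The term with two is $O(\Lambda^2\nu_a\beta_a^2)=O(\Lambda\beta_a^3)$. ∎

The same estimates give a stability property. Suppose that $H$ lies in the support of $F_\phi$ and $|x|\le4n^\delta$. Then $|x|\,\|G^{1/2}A_aG^{1/2}\|=o(1)$, so $\|H+xA_a\|<E+\gamma s_0$. The resolvent series, (B.3) and (B.4) show that each $T_\iota$ changes by $o(n^{-1/8})$. In particular, $H+xA_a$ is good.

### B.3. Interpolation

Let $g_a$ be independent standard Gaussian variables, and let $H^g$ be the linearization of $X^g$. Set
$$H_t=H^g+\sum_a\big(\sqrt t\,\varepsilon_a+\sqrt{1-t}\,g_a\big)A_a+(1-t^{3/2})\,\Xi .$$
Then $H_1=H$, and $H_0$ in this interpolation has the law of $H^\flat$.

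We use the cumulant expansion [6, Section 4.3]:
$$\mathbb E\varepsilon_af(\varepsilon_a)=\mathbb Ef'(\varepsilon_a)+\tfrac12\kappa_a\mathbb Ef''(\varepsilon_a)+\mathcal R,$$
$$|\mathcal R|\lesssim\sup_{|x|\le n^\delta}|f'''(x)|+\mathbb E\big[\varepsilon_a^4\mathbf 1\{|\varepsilon_a|>n^\delta\}\big]\sup_x|f'''(x)|.$$
The second order terms cancel against Gaussian integration by parts. The events $|\varepsilon_a|>n^\delta$ contribute less than any power of $n$. Writing $F=F_\phi$, we obtain
$$\frac{d}{dt}\mathbb EF(H_t)=\frac{\sqrt t}4\,\mathbb E\Big[\sum_a\kappa_a\partial_a^3F-6\,\partial_\Xi F\Big](H_t)+O\Big(\mathbb E\sum_a\sup_{|x|\le2n^\delta}|\partial_a^4F(H_t+xA_a)|\Big)+O(n^{-1}).$$

Expand the bracket by the chain rule. After summation over $a$, the main terms of (B.5) cancel $6\,\partial_\Xi F$ exactly, by the definition of $\Xi$. By (B.1), Lemma B.1 and Hölder's inequality, what remains is at most
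$$Cn^{4\delta}\big(\sup_\iota\|\beta\|_3^3+\sup_\iota\|\rho\|_{3/2}\,\sup_\iota\|\beta\|_3\big)\lesssim n^{6\delta-\tau/3}.$$

For the fourth order term, the stability property allows us to use (B.1) at $\mathbf T(H_t)$, and (B.4) at all the shifted matrices. We must then sum over $a$ the products
$$(\rho+\beta^2)\nu^2,\qquad(\rho+\beta^2)\nu\beta,\qquad(\rho+\beta^2)^2,\qquad(\rho+\beta^2)\beta^2,\qquad\beta^4,$$
in which different factors may have different indices $\iota$. By (B.3),
$$\sum_a\rho_a\nu_a^2\lesssim n^{\delta-2\tau},\qquad\sum_a\beta_a^2\nu_a^2\le\|\beta\|_3^2\Big(\sum_a\nu_a^6\Big)^{1/3}\lesssim n^{-\tau},\qquad\sum_a\rho_a^2\lesssim n^{-1/3+2\delta}.$$
The other products are bounded by the third order sums, since $\beta_a,\nu_a\le1$.

Therefore $|\frac d{dt}\mathbb EF(H_t)|\lesssim n^{6\delta-\tau/3}$, uniformly in $t\in(0,1)$. Taking $\delta<\tau/20$ and integrating proves (B.2). ∎
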